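# Overrelaxation gives a square-root speed-up beyond the Gaussian case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Overrelaxation replaces the random draws of a Gibbs sampler by reflections. For two-block Gaussian targets it reduces $t$ steps to about $\sqrt t$. We prove that this remains true when arbitrary convex single-site potentials, including hard constraints, are added. A suitable schedule of at most $4\sqrt t$ expected updates dissipates at least one tenth as much relative entropy as $t$ Gibbs updates, in every dimension and from every initial law of finite entropy.

As a consequence, truncated Gaussians, Bayesian lasso posteriors and other "quadratic plus separable convex" targets of condition number $\kappa$ can be sampled from a cold start with $O(\sqrt\kappa\log(d/\varepsilon))$ matrix–vector products when $\log^3(d/\varepsilon)\le\kappa\le d$. This is optimal, and the previous bound for this class was linear in $\kappa$. We also obtain accelerated, nearly dimension-free samplers for probit and logistic regression.

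## 1. Introduction

### The problem

Adler [Ad] introduced overrelaxation to suppress the random-walk behaviour of the Gibbs sampler. Brown and Woch [BW] and Neal [Ne] gave rejection-free versions for non-Gaussian conditionals. The square-root gain is understood for Gaussian targets, where the dynamics is linear [BF, Wo, FP]. Neal [Ne, §2.3] pointed out that the theory was incomplete, and Fox and Parker [FP, §7] asked whether the acceleration extends to non-normal distributions.

A related question concerns complexity. Consider
$$\mu(dx)\propto \exp\Big(-\tfrac12x^TQx-\sum_{i=1}^d u_i(x_i)\Big)dx,\qquad u_i\text{ convex},\tag{1}$$
with condition number $\kappa$. Accelerated proximal gradient descent finds the mode with $\tilde O(\sqrt\kappa)$ products by $Q$. When $u_i=0$, that many products also suffice to sample. Do they suffice for every convex $u_i$?

We prove the square-root speed-up for two-block log-concave targets with bilinear coupling, defined in (2) below, and deduce a positive answer to the second question.

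### Best previous results

- **The class (1).** Ascolani, Lavenant and Zanella [ALZ] proved that $O(\kappa\log(H_0/\varepsilon))$ Gibbs sweeps suffice, where $H_0$ is the initial relative entropy. For general composite targets, Liu and Chewi [LC] obtain $\tilde O(\kappa\sqrt d)$ iterations.
- **Probit regression.** Ascolani and Zanella [AZ] bound the mixing time of the Albert–Chib sampler by $(2+\lambda)\log(H_0/\varepsilon)$, with $\lambda$ as in Corollary 5. They show that the linear dependence on $\lambda$ is essentially sharp for that sampler.
- **Smooth strongly log-concave targets.** Chen, Chewi, Lu and Zhang [CCLZ] and Yuan, Guo and Chen [YGC] combine a Gaussian reflection with bouncy-particle dynamics. They use $\tilde O(\sqrt\kappa\,d^{1/4})$ queries from a warm start. Bounds without a warm start include $\tilde O(\kappa^{2/3}d^{1/3})$ [CCRZ], $\tilde O(\kappa^{6/7}d^{1/4})$ [YGC] and Lu and Luo's $\tilde O(\sqrt\kappa\,d)$; see [ZS2, Table 1]. For $\kappa=2$ and constant accuracy, $d^{o(1)}$ queries suffice [OA] and $e^{\Omega(\log^{1/3}d)}$ are necessary [ZS2]. Polylogarithmic dependence on $d$ therefore requires some structure.
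- **Continuous time.** Accelerated entropy decay is known for underdamped Langevin dynamics [Lu] and for randomized Hamiltonian Monte Carlo with exact flows [MSWW].

To our knowledge, no earlier sampler for (1), or for probit or logistic posteriors, combined $\sqrt\kappa$ with polylogarithmic dependence on the dimension.

### The idea

We take our approach from the relaxation schemes of Besse, Descombes, Dujardin and Lacroix-Violet [BDDL] for nonlinear Schrödinger equations. There an auxiliary variable lives on a staggered time grid and is updated by the reflection $\Upsilon_{n+1/2}+\Upsilon_{n-1/2}=2|\varphi_n|^2$. For general nonlinearities, they replace it by a nonlinear relation, symmetric in the old and new values, that conserves an extended energy exactly. Their convergence proof treats the discrete velocity as an additional unknown.

Here the nonlinear relation is the Brown–Woch reflection, and the conserved energy is relative entropy. It splits exactly into a marginal part and a kinetic part carried by a discrete velocity.

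There are two new ingredients. The first is a discrete wave inequality in Wasserstein distance whose only error term is the kinetic part (Lemma 10). The second is a schedule of decreasing run lengths that makes these errors telescope.

## 2. Setting and results

A *site potential* is a function $u:\mathbb R\to(-\infty,\infty]$ that is finite and convex on a nonempty open interval and $+\infty$ elsewhere. Let $u_i,v_j$ be site potentials and let $B$ be a $d_2\times d_1$ matrix with operator norm $\|B\|\le1$. Assume that
$$\pi(dx,dy)\propto\exp\Big(-\tfrac12|x|^2-\tfrac12|y|^2+\langle y,Bx\rangle-\sum_iu_i(x_i)-\sum_jv_j(y_j)\Big)dx\,dy\tag{2}$$
is a probability measure, with marginals $\pi_X,\pi_Y$. We call $x$ and $y$ the *blocks*.

For a value $z$ of either block, let $K(z,\cdot)$ be the conditional law of the other block. It is a product of one-dimensional laws
$$\nu_a(ds)\propto e^{as-s^2/2-u(s)}\,ds,\tag{3}$$
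where $a$ is a coordinate of $Bx$ or $B^Ty$. This formula defines $K(z,\cdot)$ for every $z$.

For a law $q$ on one block, let $H(q)$ be its relative entropy (KL divergence) with respect to the corresponding marginal of $\pi$. Define $\chi^2(q)$ similarly. We write $W$ for the quadratic Wasserstein distance, with values in $[0,\infty]$.

We use two $\pi$-preserving *updates* of one block given the other.

- A **heat-bath** update draws the block from $K$. Thus $qK^t$ is the law after $t$ alternating Gibbs updates.
- A **reflection** replaces each coordinate $s$ by $F^{-1}(1-F(s))$, where $F$ is its conditional distribution function. If $v_j=0$ for all $j$, this is $y\mapsto2Bx-y$.

Each update takes one product with $B$ or $B^T$ and at most one evaluation of $F$ and of $F^{-1}$ per coordinate. We treat these scalar evaluations as exact. For interval constraints and $\ell^1$ penalties they are explicit in terms of the normal distribution function $\Phi$ and its inverse.

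**Runs.** Start from a value $Z_0$ of one block and draw $Z_1\sim K(Z_0,\cdot)$. For $n\ge1$, let $Z_{n+1}$ be the reflection of $Z_{n-1}$ given $Z_n$. A *run of length $n\ge0$* returns $Z_n$ and costs $n$ updates.

**Cycles.** Let $(S_j)$ be simple random walk on $\mathbb Z$ started at $0$. Let $N_k=|S_J|$, where $J$ is independent of the walk and uniform on $\{k,k+1\}$. For $t$ a power of two, the *cycle* $\mathcal C_t$ consists of consecutive runs of independent lengths
$$N_t,\ N_{t/2},\ \dots,\ N_4,\ N_2,\ 1.$$
Each run starts from the output of the previous one. This is hybrid overrelaxation [Wo] with a particular schedule. If the input has law $q$, we write $q^\omega$ for the law of the output given the list $\omega$ of lengths.

**Theorem 1.** *For every target (2), every power of two $t$, and every law $q$ on either block with $H(q)<\infty$,*
$$H(q)-\mathbb E\,H(q^\omega)\ \ge\ \frac1{10}\big(H(q)-H(qK^t)\big).$$
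*The expected number of updates in $\mathcal C_t$ is at most $4\sqrt t$.*

**Corollary 2 (mixing).** *Suppose that $0<\alpha\le1$ and*
$$W^2(q,\pi_X)\le 2H(q)/\alpha\quad\text{for all laws $q$ on }\mathbb R^{d_1}.\tag{4}$$
*If $\|B\|<1$, this holds with $\alpha=1-\|B\|^2$. Let $0<\varepsilon\le H_0$. From any law on either block with $H(q)\le H_0$, at most*
$$1+20\,\alpha^{-1/2}\,\lceil20\log(2H_0/\varepsilon)\rceil$$
*updates produce a pair whose law $P$ satisfies $\mathrm{KL}(P\|\pi)\le\varepsilon$.*

For example, take the lattice free field in a box of side $L$, in a fixed lattice dimension and with Dirichlet boundary conditions. Add any convex on-site potential, such as $\phi^4$ or a hard wall. The even and odd sites form the blocks, and $1-\|B\|\asymp L^{-2}$. Hence $O(L\log(2H_0/\varepsilon))$ checkerboard sweeps suffice. The heat-bath algorithm has relaxation time of order $L^2$ already for the free field.

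The square root is optimal for each individual target. Let $\rho$ be the maximal correlation of the two blocks, that is, the norm of $K$ on mean-zero $L^2$ functions. The Gibbs sampler has relaxation time of order $(1-\rho)^{-1}$.

**Corollary 3 (optimal relaxation time).** *Let $\rho<1$.*

*(a) If $t\ge(1-\rho)^{-1}$, then $\mathcal C_t$ satisfies $\mathbb E\chi^2(q^\omega)\le\frac{19}{20}\chi^2(q)$.*

*(b) Any mixture of compositions of $\pi$-preserving single-block kernels, using $n$ kernels on average, has norm at least $1-n\sqrt{8(1-\rho)}$ on mean-zero functions in $L^2(\pi)$.*

The next result requires no block structure in $Q$.

**Corollary 4 (quadratic plus separable).** *In (1), let the $u_i$ be site potentials and let $0\preceq Q\preceq\beta I$. Suppose $\mu$ is $\alpha$-strongly log-concave with mode $x^*$ in the closure of its domain, and $\kappa=\beta/\alpha\ge2$. Given a point $x_0$ and $0<\varepsilon\le\frac12$, put*
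$$\Lambda=\log\frac{\kappa\,(d+\alpha|x_0-x^*|^2)}{\varepsilon}.$$
*One can sample within total variation distance $\varepsilon$ of $\mu$ using*
$$O(\sqrt\kappa\,\Lambda+\Lambda^2\log\kappa)$$
*products with $Q$ and $O(d\sqrt\kappa\,\Lambda)$ scalar evaluations.*

Zhou and Suzuki [ZS1], sharpening [CDLLN], proved that centered Gaussians already require
$$\Omega\big(\min\{d,\ \sqrt\kappa\log(1+d/(\sqrt\kappa\,\varepsilon))\}\big)$$
products when $\kappa\ge4$ and $\varepsilon\le1/16$. Therefore, **if the mode is given, $\varepsilon\le1/16$ and $\log^3(d/\varepsilon)\le\kappa\le d$, the matrix–vector complexity of sampling (1) is $\Theta(\sqrt\kappa\log(d/\varepsilon))$.**

Next consider binary regression with $n$ observations, $p$ parameters and a centered Gaussian prior. After whitening the prior and absorbing the labels into the design matrix $A$, the posterior is
$$\mu(d\theta)\propto e^{-|\theta|^2/2}\prod_{j=1}^n\ell((A\theta)_j)\,d\theta.$$

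**Corollary 5 (regression).** *Let $\lambda=\|A\|^2$, $0<\varepsilon\le\frac12$ and $\Lambda=\log(n(1+\lambda)/\varepsilon)$. Starting from the prior, one reaches relative entropy at most $\varepsilon$ with respect to $\mu$ in*

- *$O(\sqrt{1+\lambda}\,\Lambda)$ updates for the probit link $\ell=\Phi$;*
- *$O(\sqrt{1+\lambda}\,\Lambda^{3/2})$ updates for the logistic link $\ell(s)=1/(1+e^{-s})$.*

*After a one-time matrix precomputation, each update costs $O(np)$ arithmetic operations and $O(n+p)$ scalar evaluations.*

Finally, separability is needed only to make the reflection cheap.

**Theorem 6.** *Replace either sum of site potentials in (2), or both, by a convex $C^2$ function of the whole block with bounded Hessian. With the reflection defined in Section 6, Theorem 1 and Corollaries 2 and 3 hold with the same constants.*

## 3. The reflection

Let $\gamma$ be the standard Gaussian measure, in any dimension, and let $\varphi=\Phi'$. We use the chain rule and data processing for relative entropy, and Prékopa's theorem that marginals of log-concave functions are log-concave. We also use Talagrand's inequality [BL, Vi]: if $\nu$ is $\alpha$-strongly log-concave, then $W^2(q,\nu)\le2\,\mathrm{KL}(q\|\nu)/\alpha$.

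Fix a site potential $u$. Let $f_a$ and $F_a$ be the density and distribution function of (3), and set
$$T(a,g)=F_a^{-1}(\Phi(g)).$$
The density is continuous and positive on an open interval, so $T$ is $C^1$ on $\mathbb R^2$ by the implicit function theorem.

**Lemma 7.** $0\le\partial_aT\le\partial_gT\le1$.

*Proof.* Put $s=T(a,g)$, so that $\partial_gT=\varphi(g)/f_a(s)$. The bound $\partial_gT\le1$ is the one-dimensional case of Caffarelli's contraction theorem [Caf], and we include its proof.

By convexity of $u$, there is $b$ such that $f_a(s+r)\le f_a(s)e^{-br-r^2/2}$ for all $r$. If $b\le g$, then
$$\Phi(g)=\int_{-\infty}^0f_a(s+r)\,dr\le f_a(s)\int_{-\infty}^0e^{-gr-r^2/2}dr=f_a(s)\frac{\Phi(g)}{\varphi(g)}.$$
If $b\ge g$, argue in the same way with $r>0$ and $1-\Phi(g)$. In both cases $f_a(s)\ge\varphi(g)$.

Now let $G\sim\gamma$. Differentiating $F_a(T(a,g))=\Phi(g)$ in $a$ gives
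$$f_a(s)\,\partial_aT=\operatorname{Cov}\big(T(a,G),\mathbf 1_{G>g}\big).$$
Both $T(a,G)$ and $G-T(a,G)$ are nondecreasing functions of $G$, so both have nonnegative covariance with $\mathbf 1_{G>g}$. Hence
$$0\le f_a(s)\,\partial_aT\le\operatorname{Cov}(G,\mathbf 1_{G>g})=\varphi(g)=f_a(s)\,\partial_gT.\qquad\square$$

Applying these maps coordinatewise gives, for each block value $z$, a map $T_z$ that pushes $\gamma$ to $K(z,\cdot)$. It is a bijection onto the open box on which $K(z,\cdot)$ has positive density. The reflection given $z$ is
$$T_z(g)\longmapsto T_z(-g).$$

**Lemma 8.** *For values $z,\tilde z$ of the same block and all $g,\tilde g$,*
$$|T_z(g)-T_{\tilde z}(\tilde g)|^2+|T_z(-g)-T_{\tilde z}(-\tilde g)|^2\le2|z-\tilde z|^2+3|g-\tilde g|^2,\tag{5}$$
$$\mathrm{KL}\big(K(z,\cdot)\,\|\,K(\tilde z,\cdot)\big)\le\tfrac12|z-\tilde z|^2.\tag{6}$$

*Proof.* Consider one coordinate, and put $b=a-\tilde a$ and $e=g-\tilde g$. By the mean value theorem and Lemma 7,
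$$T(a,g)-T(\tilde a,\tilde g)=\sigma b+\tau e\quad\text{with}\quad0\le\sigma\le\tau\le1.$$
This number is a convex combination of $0$, $e$ and $b+e$. Its square is therefore at most $\max\{e^2,(b+e)^2\}$. Likewise, the squared difference at $-g,-\tilde g$ is at most $\max\{e^2,(b-e)^2\}$.

The sum of these maxima equals $2e^2$, $e^2+(b\pm e)^2$ or $2b^2+2e^2$. Each is at most $2b^2+3e^2$. Summing over coordinates and using $\|B\|\le1$ gives (5).

Since $T(a,\cdot)$ is 1-Lipschitz, $\nu_a$ has variance at most one. The log-partition function $\psi(a)$ of (3) thus satisfies $\psi''\le1$, and
$$\mathrm{KL}(\nu_a\|\nu_{\tilde a})=\psi(\tilde a)-\psi(a)-\psi'(a)(\tilde a-a)\le b^2/2.$$
Summing over coordinates gives (6). $\square$

The coefficient $2$ in (5) allows us to iterate the inequality without exponential growth. The next section uses only (5), (6), and the fact that $T_z$ is an invertible transport from $\gamma$ to $K(z,\cdot)$.

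## 4. Proof of Theorem 1

### 4.1 Gibbs updates convert distance into entropy

Taking $g=\tilde g\sim\gamma$ in (5) shows that, for laws $p,r$ on the same block,
$$W(pK,rK)\le W(p,r).\tag{7}$$
The following lemma is an instance of the shifted composition method of Altschuler and Chewi [AC].

**Lemma 9.** *For every integer $m\ge1$,*
$$H(pK^m)\le H(r)+\frac{W^2(p,r)}{2m}.$$

*Proof.* Assume the right side is finite, and let $(Z,\tilde Z)$ be an optimal coupling of $p$ and $r$.

For $m=1$, compare the two measures
$$r(d\tilde z)\,\mathbb P(dz\mid\tilde z)\,K(z,dz')\qquad\text{and}\qquad\pi_\bullet(d\tilde z)\,\mathbb P(dz\mid\tilde z)\,K(\tilde z,dz'),$$
where $\pi_\bullet$ is the marginal of $\pi$ on the block of $r$. By the chain rule and (6), their relative entropy is at most $H(r)+W^2(p,r)/2$. Their $z'$-marginals are $pK$ and the other marginal of $\pi$. Data processing gives the claim.

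For $m\ge2$, let $p'$ be the law of $\tilde Z+(Z-\tilde Z)/m$. The case $m=1$ and (7) give
$$H(p'K)\le H(r)+\frac{W^2(p,r)}{2m^2},\qquad W(pK,p'K)\le\frac{m-1}mW(p,r).$$
Apply the case $m-1$ to the pair $(pK,p'K)$, and use $\frac1{2m^2}+\frac{m-1}{2m^2}=\frac1{2m}$. $\square$

### 4.2 The conservation law and a discrete wave inequality

Consider a run with $Z_0\sim q$ and $H(q)<\infty$. Let $q_n$ be the law of $Z_n$, and put
$$D_n=H(q)-H(q_n).$$
Extend both sequences evenly: $q_{-n}=q_n$ and $D_{-n}=D_n$.

**Lemma 10.** *For every $n\in\mathbb Z$ we have $D_n\ge0$. For every law $r$ on the block of $q_n$,*
$$W^2(q_{n+1},rK)+W^2(q_{n-1},rK)\le2W^2(q_n,r)+6D_n.\tag{8}$$

*Proof.* For $n=0$ this is (7), since $q_{\pm1}=qK$. By symmetry we may assume $n\ge1$.

Regard each consecutive pair $(Z_{n-1},Z_n)$ as a point $(x,y)$. The law of $(Z_0,Z_1)$ has relative entropy $H(q)$ with respect to $\pi$. Reflections are $\pi$-preserving bijections, so the same holds for every consecutive pair.

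Define the discrete velocity $G_n=T_{Z_n}^{-1}(Z_{n-1})$, so that
$$Z_{n-1}=T_{Z_n}(G_n),\qquad Z_{n+1}=T_{Z_n}(-G_n).$$
The bijection $(z,z')\mapsto(z,T_z^{-1}(z'))$ sends $\pi$ to the product of its $z$-marginal and $\gamma$. The chain rule now gives the conservation law
$$H(q)=H(q_n)+\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(G_n\mid Z_n)\,\|\,\gamma\big).$$
Thus the last term equals $D_n$, which is therefore nonnegative.

Apply Talagrand's inequality conditionally on $Z_n$, choosing the optimal couplings measurably [Vi, Cor. 5.22]. This gives $\tilde G\sim\gamma$, independent of $Z_n$, with
$$\mathbb E|G_n-\tilde G|^2\le2D_n.$$
Let $\tilde Z\sim r$ be optimally coupled with $Z_n$, and conditionally independent of $(G_n,\tilde G)$ given $Z_n$. Then $\tilde G$ is independent of $\tilde Z$. Hence both $T_{\tilde Z}(\tilde G)$ and $T_{\tilde Z}(-\tilde G)$ have law $rK$.

Apply (5) to $(Z_n,G_n)$ and $(\tilde Z,\tilde G)$ and take expectations. $\square$

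### 4.3 A run of length about $\sqrt k$ tracks $k$ Gibbs updates

The next lemma is a nonlinear counterpart of Carne's transmutation formula [Car], which rests on the identity $\cos^k\theta=\mathbb E\cos(S_k\theta)$.

**Lemma 11.** *Let $k\ge1$, let $J$ be uniform on $\{k,k+1\}$ and independent of the walk, and let $N=|S_J|$. Then*
$$\mathbb E\,W^2(q_N,qK^J)\le6(k+1)\,\mathbb ED_N.$$

*Proof.* Write $p_j(n)=\mathbb P(S_j=n)$ and
$$E_j=\sum_np_j(n)\,W^2(q_n,qK^j).$$
The sum is over $n\equiv j\pmod 2$, so the two laws in each term live on the same block. We have $E_0=0$. Averaging (8) with $r=qK^j$ gives
$$E_{j+1}\le E_j+3\sum_np_j(n)D_n.\tag{9}$$

Whenever $p_j(n)>0$, the binomial formula gives
$$\frac{p_{j+2}(n)}{p_j(n)}=\frac{(j+1)(j+2)}{(j+2)^2-n^2}\ge\frac{j+1}{j+2}.$$
Hence $p_j\le(j+2)p_{j+2}-jp_j$ at every $n$. Summing over $0\le j<k$, we get
$$\sum_{j<k}p_j\le kp_k+(k+1)p_{k+1}.$$
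Together with (9) and $D_n\ge0$, this yields
$$\frac{E_k+E_{k+1}}2\le3\sum_n\Big(\sum_{j<k}p_j(n)+\tfrac12p_k(n)\Big)D_n\le3(k+1)\sum_n\big(p_k(n)+p_{k+1}(n)\big)D_n.$$
The left side is $\mathbb EW^2(q_N,qK^J)$, and the right side is $6(k+1)\mathbb ED_N$. $\square$

### 4.4 Telescoping over scales

Let $\Delta_k(q)=H(q)-H(qK^k)$. Take $k=2m$ in Lemma 11, and apply Lemma 9 with $p=q_N$ and $r=qK^J$. Since $J\ge2m$ and $K$ does not increase $H$,
$$\mathbb EH(q_NK^m)\le H(qK^{2m})+\frac{6(2m+1)}{2m}\,\mathbb ED_N\le H(qK^{2m})+9\,\mathbb ED_N.$$
By definition, $H(q_NK^m)=H(q)-D_N-\Delta_m(q_N)$. Therefore
$$\Delta_{2m}(q)\le10\big(H(q)-\mathbb EH(q_N)\big)+\mathbb E\,\Delta_m(q_N).\tag{10}$$

We prove by induction that
$$\Delta_t(q)\le10\big(H(q)-\mathbb EH(q^\omega)\big)$$
for all $q$ of finite entropy. For $t=1$ this holds because $q^\omega=qK$. The cycle $\mathcal C_{2m}$ is a run of length $N=N_{2m}$ followed by an independent copy of $\mathcal C_m$. By the induction hypothesis, the last term of (10) is at most $10(\mathbb EH(q_N)-\mathbb EH(q^\omega))$. Substituting this into (10) completes the induction.

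For the cost, Cauchy–Schwarz gives $\mathbb EN_k\le\sqrt{k+1/2}\le\sqrt{5k/4}$ for $k\ge2$. The expected number of updates is thus at most
$$1+\sqrt{5/4}\,(2+\sqrt2)(\sqrt t-1)\le4\sqrt t.$$
This proves Theorem 1. $\square$

## 5. Proofs of the corollaries

### Corollary 2

The function $\pi(x,y)e^{(1-\|B\|^2)|x|^2/2}$ is log-concave. By Prékopa's theorem, $\pi_X$ is $(1-\|B\|^2)$-strongly log-concave. This proves the assertion about (4).

Choose a power of two $t\in[3/\alpha,6/\alpha)$. For $q$ on the $x$-block, Lemma 9 with $r=\pi_X$ and (4) give $H(qK^m)\le H(q)/(\alpha m)$. For $q$ on the $y$-block, apply this bound to $qK$ with $m=t-1$. In both cases $H(qK^t)\le H(q)/2$.

By Theorem 1, each cycle multiplies the expected entropy by at most $19/20$. After $s=\lceil20\log(2H_0/\varepsilon)\rceil$ independent cycles, the expected entropy is at most $\varepsilon/2$.

To obtain a deterministic bound on the cost, draw all the run lengths in advance and condition on their sum being at most $8s\sqrt t\le20s\alpha^{-1/2}$. By Markov's inequality this event has probability at least $1/2$. Conditioning on it at most doubles the expected entropy.

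Finish with one heat-bath update. Given the schedule, the resulting pair has the same relative entropy as the block from which it was drawn. Convexity of relative entropy removes the conditioning on the schedule. $\square$

For later use, this procedure makes only $O(s\log t)$ heat-bath updates.

### Corollary 3

(a) Let $q$ have density $1+\tau f$ with respect to a marginal of $\pi$, where $f$ is bounded with mean zero. Each of the finitely many laws $q^\omega$, and also $qK^t$, has a density of the same form. Since
$$H(q)=\tfrac12\tau^2\|f\|_2^2+O(\tau^3),$$
letting $\tau\to0$ in Theorem 1 gives the same inequality with $\chi^2$ in place of $H$. It extends to all $L^2$ densities by approximation. Finally, $\chi^2(qK^t)\le\rho^{2t}\chi^2(q)\le\frac12\chi^2(q)$.

(b) Let $f(x)$ and $h(y)$ have mean zero and variance one, and put $\delta=\|f-h\|_{L^2(\pi)}$. Run the updates in stationarity. An update of $y$ does not change $f(X)$. An update of $x$ keeps $Y$ fixed, and both the old and the new $f(X)$ are at $L^2$ distance $\delta$ from $h(Y)$.

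After $n$ updates, therefore, $\|f(X_n)-f(X_0)\|_2\le2n\delta$, and
$$\mathbb Ef(X_0)f(X_n)\ge1-2n\delta.$$
This bound is linear in $n$, so it passes to mixtures. The infimum of $\delta$ is $\sqrt{2(1-\rho)}$. $\square$

Part (b) is the usual square-root barrier for lifted chains; compare [CLP, EL].

### Corollary 4

Rescale $x$ so that $\beta=1/2$ and $\alpha=1/(2\kappa)$. In (2), take $B=(I-Q)^{1/2}$ and $v_j=0$. Integrating out $y$ gives $\pi_X=\mu$, so (4) holds. This is the Hubbard–Stratonovich augmentation.

**Initial entropy.** We recall why $\mathbb E_\mu|X-x^*|^2\le d/\alpha$. Translate so that $x^*=0$, and let $V$ be the lower semicontinuous version of the potential. The function $V-\frac\alpha2|\cdot|^2$ is convex and minimal at $0$. For $0<s<1$ it follows that
$$V(sx)\le V(x)-\tfrac\alpha2(1-s^2)|x|^2.$$
Integrating $e^{-V(sx)}$ gives $s^{-d}\ge1+\frac\alpha2(1-s^2)\mathbb E|X|^2$. Now let $s\uparrow1$.

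Begin with one heat-bath update from $x_0$. By Lemma 9,
$$H(\delta_{x_0}K)\le\tfrac12\mathbb E_\mu|X-x_0|^2\le2\kappa\big(d+\alpha|x_0-x^*|^2\big).$$
By Corollary 2 and Pinsker's inequality, $O(\sqrt\kappa\Lambda)$ updates give total variation error at most $\varepsilon/2$. At most $M=O(\Lambda\log\kappa)$ of them are heat-bath updates.

**Implementation.** Store $a=By$ instead of $y$. Updates of $x$ depend on $y$ only through $a$. The reflection of $y$ becomes
$$a\leftarrow2(I-Q)x-a,$$
which costs one product with $Q$. The heat-bath update of $y$ becomes $a\leftarrow(I-Q)x+B\xi$ with $\xi\sim\gamma$.

Replace $B\xi$ by $P_r(Q)\xi$, where $P_r$ is the degree-$r$ Taylor polynomial of $\sqrt{1-s}$. The nonconstant Taylor coefficients are negative and sum to $-1$. Hence
$$1\le P_r(s)/\sqrt{1-s}\le1+2^{-r}\qquad(0\le s\le\tfrac12).$$
Let $\tau_i$ be the values of this ratio at the eigenvalues of $Q$. The relative entropy of $P_r(Q)\xi$ with respect to $B\xi$ is
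$$\tfrac12\sum_i(\tau_i^2-1-2\log\tau_i)\le\sum_i(\tau_i-1)^2\le d\,4^{-r}.$$
All the replacements together thus change the output law by at most $M\sqrt d\,2^{-r}$ in total variation. Some $r=O(\Lambda)$ makes this at most $\varepsilon/2$. The extra cost is $Mr=O(\Lambda^2\log\kappa)$ products. $\square$

### Corollary 5

Write $\gamma_\eta$ for the centered Gaussian law of variance $\eta$. Suppose $-\log w$ is a site potential, and consider
$$\tilde\mu(d\theta)\propto e^{-|\theta|^2/2+\langle c,\theta\rangle}\prod_j(w*\gamma_\eta)((A\theta)_j)\,d\theta.\tag{11}$$
This is the $\theta$-marginal of the density proportional to
$$\exp\Big(-\tfrac12|\theta|^2+\langle c,\theta\rangle-\tfrac12|y-\eta^{-1/2}A\theta|^2\Big)\prod_jw(\sqrt\eta\,y_j).$$
Put $C=I+A^TA/\eta$ and $x=C^{1/2}\theta$. The density then has the form (2), with linear $u_i$ and
$$B=\eta^{-1/2}AC^{-1/2},\qquad1-\|B\|^2=(1+\|A\|^2/\eta)^{-1}.\tag{12}$$

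For both links, $0\le-\log\ell(s)=O(1+s^2)$. The prior therefore satisfies $\mathrm{KL}(\gamma\|\mu)=O(n(1+\lambda))$.

For probit regression, $\Phi=\mathbf 1_{(0,\infty)}*\gamma_1$. The construction above is then the Albert–Chib augmentation, and Corollary 2 applies directly.

For logistic regression, write $\ell(s)=\frac12e^{s/2}\operatorname{sech}(s/2)$. We use an approximate deconvolution.

**Lemma 12.** *For $0<\eta\le1$, there is a positive log-concave function $w$ such that*
$$\Big|\frac{(w*\gamma_\eta)(s)}{\operatorname{sech}s}-1\Big|\le6e^{-1/(36\eta)}\qquad\text{for all }s\in\mathbb R.$$

*Proof.* Let $\xi\sim\gamma_\eta$ and define $w(s)=\mathbb E[\operatorname{sech}(s+i\xi)\mathbf 1_{|\xi|\le1/3}]$. By symmetry, $w$ is real. Since
$$\operatorname{Re}\operatorname{sech}(s+i\xi)=\frac{\cosh s\cos\xi}{\cosh^2s-\sin^2\xi},$$
we have
$$w(s)=\sum_{k\ge0}c_k\operatorname{sech}^{2k+1}s,\qquad c_k=\mathbb E[\cos\xi\,\sin^{2k}\xi\,\mathbf 1_{|\xi|\le1/3}]\in(0,9^{-k}c_0].$$

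Fix $s$, and give $k$ the probability weight $b_k\propto c_k\operatorname{sech}^{2k}s$. Then $b_k\le9^{-k}\operatorname{sech}^2s$ for $k\ge1$. Termwise differentiation gives
$$\begin{aligned}(\log w)''(s)&=-\operatorname{sech}^2s\ \mathbb E_b[2k+1]+\tanh^2s\ \operatorname{Var}_b(2k+1)\\&\le\operatorname{sech}^2s\,\Big(-1+4\sum_{k\ge1}k^29^{-k}\Big)=-\tfrac{19}{64}\operatorname{sech}^2s.\end{aligned}$$
Thus $w$ is log-concave.

Let $\zeta$ be an independent copy of $\xi$. Then
$$(w*\gamma_\eta)(s)=\mathbb E[\operatorname{sech}(s+\zeta+i\xi)\mathbf 1_{|\xi|\le1/3}].$$
The event $|\zeta+i\xi|\le1/3$ has probability $1-\tau$, where $\tau=e^{-1/(18\eta)}$. By rotation invariance and the mean value property of holomorphic functions, it contributes exactly $(1-\tau)\operatorname{sech}s$.

Whenever $|\xi|\le1/3$,
$$|\operatorname{sech}(s+\zeta+i\xi)|\le e^{|\zeta|}\operatorname{sech}s/\cos(1/3).$$
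Also $\mathbb Ee^{2|\zeta|}\le2e^2$. By Cauchy–Schwarz, the total relative error is at most $\tau+\sqrt{2e^2\tau}/\cos(1/3)\le6\sqrt\tau$. $\square$

Take $\eta=1/(36\log(36n/\varepsilon))$, so that the error in Lemma 12 is at most $\delta=\varepsilon/(6n)$. Use (11) with $A/2$ in place of $A$ and with $c=A^T\mathbf 1/2$. Then
$$\Big|\log\frac{d\tilde\mu}{d\mu}\Big|\le n\log\frac{1+\delta}{1-\delta}\le\frac\varepsilon2.$$
Relative entropies with respect to $\mu$ and $\tilde\mu$ therefore differ by at most $\varepsilon/2$. Apply Corollary 2 to $\tilde\mu$ with accuracy $\varepsilon/2$, and use (12). $\square$

## 6. Non-separable potentials: proof of Theorem 6

Let $U\in C^2(\mathbb R^d)$ be convex with bounded Hessian, and let
$$\nu_a(dx)\propto e^{-U(x)-|x-a|^2/2}dx.$$
The Brascamp–Lieb inequality gives $\operatorname{Cov}(\nu_a)\preceq I$, so (6) follows as before. It remains to construct bijections $T(a,\cdot)$ that push $\gamma$ to $\nu_a$ and satisfy (5). The reflection is again $T(a,g)\mapsto T(a,-g)$.

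**Construction.** We use the heat-flow transport of Kim and Milman [KM]. Put $U_s=-\log(e^{-U}*N(0,sI))$ and $U_0=U$. By Prékopa's theorem, $U_s$ is convex. Differentiating under the integral gives
$$\nabla^2U_s\preceq\min\{1/s,\ \sup\|\nabla^2U\|\}\,I.$$
For $0\le c\le1$, solve
$$\dot x_c=-\nabla U_{1-c^2}(\xi_c),\qquad\xi_c=(1-c)a+cx_c,\qquad x_0=a+g,$$
and set $T(a,g)=x_1$. The vector field is continuous and uniformly Lipschitz in $x$, so $T(a,\cdot)$ is a bijection.

To identify the image of $\gamma$, let $X\sim\nu_a$ and $G\sim\gamma$ be independent, and set
$$X_c=a+c(X-a)+\sqrt{1-c^2}\,G.$$
Write $s=1-c^2$ and $\xi=a+c(x-a)$. Given $X_c=x$, the law of $X$ is proportional to $e^{-U}N(\xi,sI)$ and has mean $\xi-s\nabla U_s(\xi)$. Substitution gives
$$\mathbb E[\dot X_c\mid X_c=x]=-\nabla U_s(\xi).$$
The laws of $X_c$ therefore solve the continuity equation of our flow. By uniqueness for Lipschitz fields, $T(a,\cdot)$ pushes $\gamma$ to $\nu_a$.

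**Proof of (5).** Compare the solutions for $(a,g)$ and $(\tilde a,\tilde g)$. Set
$$b=a-\tilde a,\qquad e=g-\tilde g,\qquad\delta_c=x_c-\tilde x_c,\qquad R_c=b+e-\delta_c.$$
Then $R_0=0$, and
$$\dot R_c=\nabla U_s(\xi_c)-\nabla U_s(\tilde\xi_c),\qquad\delta_c=\xi_c-\tilde\xi_c+(1-c)(e-R_c).$$
Since $U_s$ is convex with $1/s$-Lipschitz gradient, co-coercivity gives $\langle\xi_c-\tilde\xi_c,\dot R_c\rangle\ge(1-c^2)|\dot R_c|^2$. Hence
$$\frac d{dc}|\delta_c|^2=-2\langle\delta_c,\dot R_c\rangle\le-2(1-c^2)|\dot R_c|^2+(1-c)\frac d{dc}|e-R_c|^2.\tag{13}$$

The odd extension of $R$ to $[-1,1]$ has mean zero, and the first nonzero eigenvalue of the Legendre operator is $2$. Thus
$$\int_0^1(1-c^2)|\dot R_c|^2\,dc\ge2\int_0^1|R_c|^2\,dc.$$
Integrate (13), treating the last term by parts. We obtain
$$|\delta_1|^2\le|b+e|^2+\int_0^1\big(-3|R_c|^2-2\langle e,R_c\rangle\big)dc\le|b+e|^2+\tfrac13|e|^2.$$
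Adding the same inequality for $-g,-\tilde g$ gives the bound $2|b|^2+\frac83|e|^2$. Since $\|B\|\le1$, this implies (5). The proofs of Theorem 1 and Corollaries 2 and 3 now apply unchanged. $\square$

In particular, Theorem 6 covers the proximal sampler [LST], whose joint density is proportional to $e^{-V(x)-|x-y|^2/(2\eta)}$. For smooth $\alpha$-strongly convex $V$ and every $\eta>0$, it gives entropy contraction by a constant factor in $O(1+(\alpha\eta)^{-1/2})$ updates. The corresponding theorem for the ideal half-turn chain of [YGC] gives $\chi^2$ contraction in $O\big((\alpha\eta)^{-1/2}\sqrt{\log(e/(\alpha\eta))}\big)$ steps, and requires $\eta\sup\|\nabla^2V\|$ to be small.

The reflection in this section requires solving a differential equation involving $\nabla U_s$, so Theorem 6 does not give a gradient-query bound for general potentials. Corollaries 4 and 5 use only the coordinatewise reflection of Section 2.
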